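\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\k{\mathbf{k}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\gl{\mathfrak{gl}}
\def\sl{\mathfrak{sl}}
\def\so{\mathfrak{so}}
\def\sp{\mathfrak{sp}}
\def\CC{\mathcal{C}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\End{\mathrm{End}}
\def\ad{\mathrm{ad}\,}
\def\ii{\mathrm{i}}
\def\la{\lambda}
\def\al{\alpha}
\def\ka{\kappa}
\def\eps{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\title{Braids inside the quantum Weyl group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent {\bf Abstract.} For every simple Lie algebra $\g$, the braid group of type $\g$ acts on the zero weight spaces of the $U_q(\g)$-modules. For generic $q$, we prove that each irreducible constituent either factors through a Hecke algebra or has Zariski-dense image in the general linear group. For $\g$ simply laced we describe the closure on all weight spaces. We also prove the conjecture of Millson and Toledano Laredo on the irreducibility of zero weight spaces of self-dual modules.

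\section{Introduction}

Let $\g$ be a complex simple Lie algebra, with Cartan subalgebra $\h$, root system $\Phi$ and Weyl group $W$. Its braid group $B$ has generators $\sigma_1,\dots,\sigma_n$, subject to the braid relations of $W$. We write $P$ for the kernel of $B \to W$, and $B',P'$ for the commutator subgroups. Let $\k$ be an algebraically closed field of characteristic $0$, and let $q \in \k$ be transcendental over $\Q$. A finite-dimensional $\g$-module $V$ deforms into a $U_q(\g)$-module $V_q$, on which $B$ acts through Lusztig's operators \cite{LUS}. This is the quantum Weyl group action. The group $P$ preserves each weight space $V_q[\mu]$, and $B$ preserves $V_q[0]$. On the part of $V_q[0]$ which has spin $j$ for the $i$-th copy of $U_q(\sl_2)$, the generator $\sigma_i$ acts by $(-1)^j q_i^{j(j+1)}$.

We call an irreducible constituent of $V_q[0]$ \emph{quadratic} if each $\sigma_i$ has at most two eigenvalues on it. It then factors through an Iwahori-Hecke algebra of $W$, for some values of the parameters. The Burau representation arises in this way from the adjoint module of $\sl_n$. In general, however, the number of eigenvalues is unbounded.

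Earlier work on these representations is about irreducibility. Kwon \cite{KWON} proved that $V_q[0]$ is irreducible for the simple $\sl_3$-modules, and he and Lusztig conjectured the same for $\sl_n$. Millson and Toledano Laredo \cite{MTL} disproved this, and translated the question into one about the root Casimir operators
$$
\ka_\al = \frac{(\al,\al)}{2}\,(e_\al e_{-\al} + e_{-\al} e_\al) \in U\g, \qquad \al \in \Phi .
$$
Their paper also contains a theorem of Etingof on generic Verma modules. We ask here for the Zariski closure of the image. Marin computed it for the representations of Hecke algebras \cite{TRANSP,IH2} and of the Birman-Wenzl-Murakami algebra \cite{BMW}; see also \cite{FLW,LRW,KUP}. To our knowledge it was not known for quantum Weyl groups outside such cases. The answer is the following.

\begin{theo} \label{main}
Let $R : B \to \GL_N(\k)$ be an irreducible constituent of $V_q[0]$ which is not quadratic. Then $R(B)$ is Zariski-dense in $\GL_N(\k)$.

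More generally, let $R = R_0 \oplus R_1 \oplus \dots \oplus R_t$, where $R_0$ is a sum of quadratic constituents and $R_1,\dots,R_t$ are non-quadratic constituents, of dimensions $N_1,\dots,N_t$. Assume that none of $R_1,\dots,R_t$ is the twist by a character of another one or of its dual. For $\g$ simply laced, it is enough that they be pairwise non-isomorphic. Then the Zariski closure of $R(B')$ is $G_0 \times \SL_{N_1} \times \dots \times \SL_{N_t}$, where $G_0$ is the closure of $R_0(B')$.
\end{theo}

For $\g$ simply laced, the Lie algebra attached to a quadratic constituent is known from \cite{TRANSP,IH2} (see \S\ref{iso}), so every irreducible constituent is accounted for.

For an arbitrary weight $\mu$, the irreducible constituents of $V_q[\mu]$ under $P$ correspond to the subspaces $M \subset V[\mu]$ which are irreducible under the $\ka_\al$ (see \S\ref{cas}). Tensor products now occur, for instance on the faces of the weight polytope. When $\g$ is simply laced, we regard every root as both long and short.

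\begin{theo} \label{weights}
Let $R$ be the constituent attached to $M \subset V[\mu]$. The Zariski closure of $R(P')$ is connected and semisimple. Write $M = M_1 \otimes \dots \otimes M_s$ according to its simple factors $G_1,\dots,G_s$.
\begin{enumerate}
\item If $\al$ is long and $\ka_\al$ is not scalar on $M$, then $\ka_\al$ acts on a single factor $M_i$. If it has at least three eigenvalues, then $G_i = \SL(M_i)$.
\item Let $\g$ be simply laced. The factors correspond to the connected components of the graph whose vertices are the $\ka_\al$ which are not scalar on $M$, two of them being joined when they do not commute on $M$. Each $G_i$ is a classical group in a minuscule representation.
\end{enumerate}
\end{theo}

One would like to know when the whole of $V_q[0]$ is irreducible. If $V$ is simple and self-dual, the Chevalley involution is implemented by an involution $\Theta_V$ of $V$, which commutes with the $\ka_\al$. This is the obstruction found in \cite{MTL}. The authors show that, for $\g$ of type $A$ or $G_2$, the space $V[0]$ is irreducible as soon as $\Theta_V$ is scalar on it. They conjecture this for every $\g$, and we prove their conjecture.

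\begin{theo} \label{conj}
Let $\g$ be any simple Lie algebra and let $V$ be simple and self-dual, with $V[0] \neq 0$. Then $V[0]$ is irreducible under the $\ka_\al$ if and only if $\Theta_V$ acts on it by a scalar.
\end{theo}

When $-1 \in W$, these modules were listed by Le Floch and Smilga \cite{LFS}. One of them is the Cartan square of the adjoint module of $E_8$. There the weights $0$, $\al$, $2\al$ have multiplicities $120$, $29$, $1$, so the image of $B$ is Zariski-dense in $\GL_{120}$.

Finally, for $\k = \C$ we get the closure in the usual topology.

\begin{cor} \label{unit}
Fix $V$. If $q$ is transcendental, of modulus $1$ and close enough to $1$, then each non-quadratic constituent of $V_q[0]$ is unitarizable, with dense image in the unitary group.
\end{cor}

The strategy for theorem \ref{main} is that of \cite{BMW}. One replaces the group by the Lie algebra generated by the residues of a flat connection, determines this Lie algebra in each irreducible representation, and separates its simple ideals by the spectrum of one residue. In \cite{BMW} the middle step is an induction along a branching rule, which is not available here. We show instead that the Lie algebra contains the spectral projections of the residues. The use of the spectrum of a generating class goes back to \cite{SERRE,FLW,LRW}. Theorem \ref{conj} is proved by a separate argument, in \S\ref{irr}. We do not decompose $V[0]$ in general, and for $\mu \neq 0$ we say nothing about the short roots of a non-simply-laced $\g$.

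\section{Casimir operators} \label{cas}

We normalize $(\al,\al) = 2$ for short roots. We take a Chevalley basis $(e_\al)$, so that the Chevalley involution is given by $\Theta(e_\al) = -e_{-\al}$ and $\Theta|_\h = -1$. The module $V$ has a positive definite Hermitian form with $e_\al^* = e_{-\al}$. We let $\CC$ be the unital algebra generated by the $\ka_\al$ in $\End(V[\mu])$. It is stable under adjoints, hence semisimple.

The \emph{$\al$-spin} is the spin for the subalgebra $\sl_2(\al)$ generated by $e_{\pm\al}$. Put $m = \mu(\al^\vee)/2$, and let $p_j$ be the projection of $V[\mu]$ on its part of $\al$-spin $j$. Then
$$
\ka_\al = (\al,\al) \sum_j \big(j(j+1) - m^2\big)\, p_j \quad \text{on } V[\mu],
$$
so that $p_j \in \CC$. On $V[0]$ the reflection $s_\al$ acts by $\sum_j (-1)^j p_j$. Thus $W$ acts on $V[0]$ through $\CC$, and $w \ka_\al w^{-1} = \ka_{w\al}$.

For $\beta \neq \pm\al$, the vector $e_\beta$ generates an $\sl_2(\al)$-submodule of $\g$ of spin at most $d_\al/2$. Here $d_\al = 1$ if $\al$ is long, and otherwise $d_\al = 2$, or $d_\al = 3$ in type $G_2$. The Clebsch-Gordan rule gives
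\begin{equation} \label{band}
p_{j'}\, \ka_\beta\, p_j = 0 \quad \text{if } |j - j'| > d_\al .
\end{equation}

The Casimir connection $d - h \sum_{\al > 0} \ka_\al \, d\al/\al$ on the set of regular elements of $\h$ is flat and $W$-equivariant \cite{MTL}. We regard $h$ as a formal variable and put $K = \C((h))$. For every $\CC$-submodule $M$ of $V[\mu]$, the monodromy is a representation $R_M$ of $P$ on $M \otimes K$, and of $B$ if $\mu = 0$. In the latter case $R_M(\sigma_i)$ is conjugate to $s_{\al_i} \exp(\pi \ii h \ka_{\al_i})$. It thus has as many eigenvalues as $\ka_{\al_i}$ has on $M$, and we call $M$ quadratic when $R_M$ is.

We use the monodromy theorem of Toledano Laredo \cite{TL,ATL} in the following form. For $q = e^{2\pi \ii h}$, the representation of $B$ on $V_q[0]$ is equivalent to $R_{V[0]}$, and the representation of $P$ on $V_q[\mu]$ is equivalent to a twist of $R_{V[\mu]}$ by a character.

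Let $L(M)$ be the Lie subalgebra of $\gl(M)$ generated by the $\ka_\al$. The next statement is the analogue of \cite{BMW}, proposition 4.2.

\begin{prop} \label{lie}
The Lie algebra of the Zariski closure of $R_M(P)$ contains $L(M) \otimes K$. In particular $R_M$ is absolutely irreducible if $M$ is irreducible.
\end{prop}

\begin{proof}
By Chen's formula, a loop around $\mathrm{Ker}\,\al$ is mapped to $\exp(hX_\al)$, with $X_\al \in L(M)[[h]]$ and $X_\al \equiv 2\pi\ii \ka_\al$ modulo $h$. Let $f$ be a polynomial vanishing on the closure. The coefficients of the series $f(\exp(thX_\al))$ are polynomials in $t$. They vanish at all integers, hence identically. Differentiating at $t = 0$, we see that $X_\al$ belongs to the Lie algebra of the closure. Suitable brackets of the $X_\al$ lie in $L(M)[[h]]$ and reduce modulo $h$ to a basis of $L(M)$. They form a basis of $L(M) \otimes K$.
\end{proof}

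Since $\CC$ is semisimple, $V_q[\mu]$ is semisimple. Its irreducible constituents are the $R_M$ with $M$ irreducible, up to a character if $\mu \neq 0$.

\section{Three idempotents}

This section is linear algebra. Let $L \subset \gl(M)$ be a complex Lie algebra which contains the identity and acts irreducibly. Then $L = \C \oplus L_1 \oplus \dots \oplus L_s$ with $L_i$ simple, and $M = M_1 \otimes \dots \otimes M_s$ with $M_i$ an irreducible $L_i$-module. We say that a non-scalar element of $\C + L_i$ \emph{belongs to the $i$-th factor}. The proof of (3) below uses a Peirce decomposition, as in the theory of Lie algebras graded by $A_2$ \cite{BM}.

\begin{prop} \label{idem}
\begin{enumerate}
\item If $x \in \gl(M)$ and $[x,L] \subset L$, then $x \in L$.
\item Let $p_1,\dots,p_l \in L$ be nonzero orthogonal idempotents with sum $1$, where $l \geq 2$. Then they all belong to the same factor, say the $i$-th one.
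\item If moreover $l \geq 3$, then $L_i = \sl(M_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The derivation $\ad x$ of $[L,L]$ is inner, and Schur's lemma concludes.

(2) A semisimple element of $L$ with nonzero components in two of the $L_i$ has at least three eigenvalues. So each $p_a$ belongs to one factor. Two idempotents in different factors have a nonzero product.

(3) We can assume $s = 1$ and, by grouping idempotents, $l = 3$. Under the $\ad p_a$ we have $L = L_0 \oplus \bigoplus_{a \neq b} L_{ab}$, where $L_0$ is block diagonal and $L_{ab} = p_a L p_b$. For $a,b,c$ distinct, $x \in L_{ab}$ and $y \in L_{bc}$, we have
\begin{equation} \label{contract}
xy = [x,y] \in L_{ac}.
\end{equation}
The $L_{ab}$ generate a nonzero ideal of $L$ contained in $L_1$, hence they generate $L_1$. Call a \emph{path} a product $x_1 \cdots x_u$ with $x_t \in L_{a_{t-1}a_t}$, and call it \emph{complete} if the three indices occur among $a_0,\dots,a_u$. By Burnside's theorem $\End(M)$ is spanned by $1$ and the paths. So the span $J$ of the complete paths is a two-sided ideal.

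Suppose $J = 0$. Then the three subalgebras generated by $L_{ab} + L_{ba}$ commute with each other, so they are ideals. As $L_1$ is simple, only one of them is nonzero. The image of the remaining idempotent is then $L$-stable, which is absurd. Hence $J = \End(M)$.

We claim that a complete path with $a_0 \neq a_u$ lies in $L$. For $u = 2$ this is (\ref{contract}). Let $u \geq 3$. The sequence of indices contains three consecutive distinct terms $a,b,c$, and (\ref{contract}) allows us to delete the middle one. The path stays complete unless $b$ occurs only once. In that case, up to symmetry, the sequence contains $a,b,c,a$, and we delete $c$ instead. The path stays complete unless $c$ also occurs only once. But then the sequence is exactly $a,b,c,a$, which is excluded. The claim follows by induction on $u$.

Therefore $L$ contains $p_a \End(M) p_b$ for all $a \neq b$, and these spaces generate $\sl(M)$.
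\end{proof}

For $l = 2$ we only have Serre's theorem (\cite{SERRE}, \S 3). If a simple Lie algebra acts irreducibly and contains a semisimple element with exactly two eigenvalues, then it is classical and the representation is minuscule.

\section{Irreducibility of weight spaces} \label{irr}

In this section $\g$ is not of type $G_2$. Let $U_k$ be the $k$-th term of the usual filtration of $U\g$, and $U_k[0]$ its part of weight zero. On a weight space, $U_2[0]$ acts through $\CC$. To generate the action of $U_3[0]$ one adds the \emph{cubic monomials} $e_a e_b e_c$, where $a,b,c$ are roots with sum $0$. The roots lying in the plane of $a,b,c$ form a subsystem $\Psi$ of type $A_2$ or $B_2$, which we call the \emph{support} of the monomial. We will deduce theorem \ref{conj} from the following.

\begin{theo} \label{cubic}
If $V$ is simple, then $U_3[0]$ acts irreducibly on each weight space of $V$.
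\end{theo}

\subsection{Tensor operators}

We say that $Y \in U\g$ has $x$-spin at most $r$ if the components of the $\sl_2(x)$-module it generates under the adjoint action all have spin at most $r$.

\begin{lemma} \label{WE}
Let $x$ be a root, $m = \mu(x^\vee)/2$, and let $Y \in U_k$ have weight $x$, where $k \geq 2$. Assume that either $Y$ has $x$-spin at most $1$ and $m \neq 0$, or $Y$ has $x$-spin at most $2$ and $|m| \in \{1/2,1\}$. Then $e_{-x}Y$ acts on $V[\mu]$ as an element of the algebra generated by $U_k[0]$.
\end{lemma}

\begin{proof}
We can assume that $Y$ generates an irreducible $\sl_2(x)$-module, of spin $r \in \{1,2\}$. Put $Y_0 = [e_{-x},Y] \in U_k[0]$. By the Wigner-Eckart theorem, the blocks $p_{j'} e_{-x} Y p_j$ and $p_{j'} Y_0 p_j$ are scalar multiples of the same reduced matrix element. Both vanish unless $j,r,j'$ satisfy the triangle inequalities. Up to a nonzero constant, the scalar for $Y_0$ is the Clebsch-Gordan coefficient $\langle j\,m; r\,0 | j'\,m\rangle$. Up to a nonzero factor (\cite{EDM}, table 2), this coefficient is $1$ if $|j-j'| = r$, it is $m$ if $|j-j'| = r-1$, and it is $3m^2 - j(j+1)$ if $r = 2$ and $j = j' \geq 1$. Under our assumptions it never vanishes. So each block of $e_{-x}Y$ is a multiple of the corresponding block of $Y_0$.
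\end{proof}

\begin{lemma} \label{cubics}
Let $X$ be a cubic monomial with support $\Psi$.
\begin{enumerate}
\item If $\mu$ is not orthogonal to $\Psi$, then $X$ acts on $V[\mu]$ through $\CC$.
\item $X + \Theta(X)$ acts on every weight space through $\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reordering $X$ only changes it by an element of $U_2[0]$. Call a root of $X$ \emph{good} if the two other root vectors have spin $1/2$ with respect to it. In type $A_2$ the three roots are good. In type $B_2$, the monomial has one long root $a$, which is good and determines the two others; we then write $X = X_a$.

(1) If a good root is not orthogonal to $\mu$, we apply lemma \ref{WE}. The remaining case is $\Psi = \{\pm\eps_i, \pm\eps_1\pm\eps_2\}$ and $X = X_a$ with $a \perp \mu$. We can take $a = \eps_1 - \eps_2$. Then $\mu$ is orthogonal neither to $a' = \eps_1+\eps_2$ nor to $x = \eps_1$. The element $T = \ka_a - \ka_{a'}$ has $x$-spin at most $2$ and weight $0$, and it is anti-invariant under $s_x$. So it has pure spin $1$. By lemma \ref{WE}, $e_{-x}[e_x,T]$ acts through $\CC$. Modulo $U_2[0]$ this element is a combination of $X_a$ and $X_{a'}$ with nonzero coefficients. We already know the result for $X_{a'}$, so it follows for $X_a$.

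(2) Let $-x$ be a good root of $X$, and $b$ another of its roots. Modulo $U_2[0]$, $X$ is a multiple of $X' = e_{-x}[e_x,\ka_b]$. We have $\Theta(X') = e_x[e_{-x},\ka_b]$, hence $X' + \Theta(X') \equiv [e_{-x}e_x,\ka_b]$ modulo $U_2[0]$.
\end{proof}

\subsection{Transport of the commutant}

Let $Z_\mu$ be the commutant of $U_3[0]$ in $\End(V[\mu])$. It is stable under adjoints. Let $\al$ be a root with $(\mu,\al) \geq 0$, and put $\nu = \mu + \al$. Then $e_\al : V[\mu] \to V[\nu]$ is onto, and its kernel is that of $e_{-\al}e_\al$. So each $z \in Z_\mu$ induces an endomorphism $z^\al$ of $V[\nu]$, with $z^\al e_\al = e_\al z$ and $e_{-\al}z^\al = z e_{-\al}$. For $X$ of weight zero we get $e_{-\al}[z^\al,X]e_\al = [z,e_{-\al}Xe_\al]$. Moreover $e_{-\al}$ is injective on $V[\nu]$, and $e_{-\al}Xe_\al = Xe_{-\al}e_\al + [e_{-\al},X]e_\al$. Hence, for $X \in U_3[0]$,
\begin{equation} \label{crit}
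z^\al \text{ commutes with } X \iff z \text{ commutes with } [e_{-\al},X]\,e_\al .
\end{equation}

\begin{prop} \label{transport}
We have $z^\al \in Z_\nu$.
\end{prop}

\begin{proof}
By (\ref{crit}), $z^\al$ commutes with $U_2[0]$. Let $X$ be a cubic monomial with support $\Psi$. By lemma \ref{cubics} we can assume $\nu \perp \Psi$. Then $\al \notin \Psi$, because $(\nu,\al) > 0$. Modulo $U_3[0]$, the element $[e_{-\al},X]e_\al$ is a combination of monomials
$$
Q = e_b\, e_c\, e_{a-\al}\, e_\al ,
$$
where $a,b,c$ are the roots of $X$ in some order and $a - \al$ is a root. The order of the factors of $Q$ does not matter modulo $U_3[0]$. We show that $z$ commutes with each such $Q$.

First assume that $\al$ is not orthogonal to $\Psi$. Since $b$ and $c$ span the plane of $\Psi$, we can assume $\al(b^\vee) \neq 0$. Then $\mu(b^\vee) = -\al(b^\vee) \in \{\pm1,\pm2\}$. Write $Q = e_bY$. By lemma \ref{WE} for $x = -b$, it suffices to see that $Y$ has $b$-spin at most $2$. This spin is an integer, and each of the three factors of $Y$ has spin at most $1$. So the only case to exclude is that all three have spin $1$. Then $b$ is short, and the middle terms $y_1,y_2,y_3$ of the three $b$-strings are short roots, orthogonal to $b$, with sum $0$. The long roots $b+y_1$ and $b+y_2$ then have inner product $2-1 = 1$. This is impossible, since inner products with a long root are even.

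Now assume $\al \perp \Psi$. If $a - \al$ is a root, then $\g$ is not simply laced, $a$ and $\al$ are short, and $y = a-\al$ is long. In particular there is no such $Q$ when $\al$ is long, and the proposition is proved for long roots. Let $\al$ be short. Replacing $z$ and $Q$ by their adjoints and $y$ by $-y$ if needed, we can write $Q \equiv Ye_y$ with $(\mu,y) \geq 0$ and $Y \in U_3$ of weight $-y$. By $\sl_2$-theory, $Y = [e_{-y},X']$ for some $X' \in U_3[0]$. As $y$ is long, $z^y$ commutes with $X'$. By (\ref{crit}), $z$ commutes with $Ye_y$.
\end{proof}

\subsection{A connectedness lemma}

Let $V$ be simple with highest weight $\la$, and let $\mu \neq \la$ be a dominant weight of $V$. Let $I$ be the set of indices $i$ such that $\mu+\al_i$ is a weight. We join $i,j \in I$ if $\mu+\al_i+\al_j$ is a weight.

\begin{lemma} \label{conn}
The graph $I$ is connected.
\end{lemma}

\begin{proof}
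Only the Levi subalgebra attached to the support of $\la-\mu$ is involved, with its simple module of highest weight $\la$. If this support is disconnected, the module is a tensor product. Then each component meets $I$, elements of $I$ in different components are joined, and we are done. So we can assume that $\la - \mu$ has full support.

We use the following fact, in the spirit of \cite{STEM}.

\smallskip
\noindent $(*)$ \emph{If $\nu$ is a dominant weight of $V$ and $\gamma$ is a positive short root with $\nu+\gamma \leq \la$, then $\nu+\gamma$ is a weight.}
\smallskip

\noindent This is clear if $\nu+\gamma$ is dominant. Otherwise there is an $l$ with $\nu(\al_l^\vee) = 0$ and $\gamma(\al_l^\vee) = -1$. Then $(\la-\nu-\gamma)(\al_l^\vee) > 0$, so $\nu + s_l\gamma = \nu+\gamma+\al_l \leq \la$. We conclude by descending induction on the height of $\gamma$.

By $(*)$, the short nodes of the Dynkin diagram lie in $I$, and adjacent short nodes are joined. This settles the simply laced case. Otherwise the diagram is a path. Let $k$ be the short node on the double bond. Let $i \in I$ be a long node, and $i'$ its neighbour in the direction of $k$. It suffices to join $i$ to $i'$ or to $k$.

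If $i' = k$, we apply $(*)$ to the short root $\al_i+\al_k$. If $i'$ is long and $\mu(\al_{i'}^\vee) = 0$, then $\mu+\al_i+\al_{i'} = s_{i'}(\mu+\al_i)$ is a weight. It is positive on $\al_i^\vee$, so $\mu+\al_{i'}$ is a weight too, and $i$ is joined to $i'$.

Finally let $i'$ be long with $\mu(\al_{i'}^\vee) > 0$. Let $J$ consist of $i$ and the nodes which $i$ separates from $k$. Starting from $\al_i$, apply reflections $s_l$ with $l \in J$ and $\mu(\al_l^\vee) = 0$, as long as they increase the height. We obtain a root $\gamma = w\al_i$ supported on $J$, where $w$ fixes $\mu$ and $\al_k$. The weight $\mu+\gamma$ is dominant, and $\mu+\gamma+\al_k \leq \la$. By $(*)$, $w(\mu+\al_i+\al_k)$ is a weight, so $i$ is joined to $k$.
\end{proof}

\subsection{Proof of theorems \ref{cubic} and \ref{conj}}

We show that $Z_\mu = \C$ by descending induction on $(\mu,\mu)$. Using $W$, we can assume that $\mu$ is dominant, and the case $\mu = \la$ is clear. Suppose that $Z_\mu$ contains an orthogonal projection $z$ whose kernel $N_0$ and image $N_1$ are both nonzero. For each positive root $\al$, the operator $z^\al$ is scalar, by proposition \ref{transport} and the induction assumption. Hence $e_\al$ kills $N_0$ or $N_1$.

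Write $e_i = e_{\al_i}$, and let $I_t$ be the set of $i$ with $e_iN_t \neq 0$. Then $I = I_0 \sqcup I_1$. Both parts are nonempty, since $V[\mu]$ contains no highest weight vector. Let $i \in I_0$ and $j \in I_1$. The bracket $[e_i,e_j]$ is zero or a root vector, so it kills $N_0$ or $N_1$. By symmetry, say it kills $N_1$. As $e_iN_1 = 0$, we get $e_ie_jN_1 = 0$. But $e_jN_1 = V[\mu+\al_j]$, so $e_i$ kills this whole weight space. By $\sl_2$-theory, $\mu+\al_i+\al_j$ is not a weight. This contradicts lemma \ref{conn}, and theorem \ref{cubic} is proved.

We turn to theorem \ref{conj}. The condition is necessary by Schur's lemma, and type $G_2$ is treated in \cite{MTL}. In the other types, assume that $\Theta_V$ is scalar on $V[0]$. Then $X$ and $\Theta(X)$ have the same action on $V[0]$, for every cubic monomial $X$. By lemma \ref{cubics} (2), $U_3[0]$ acts through $\CC$, and theorem \ref{cubic} concludes. \qed

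\medskip
By lemma \ref{cubics} (1), the same argument shows that $V[\mu]$ is irreducible under $\CC$ whenever $V$ is simple and $\mu$ is orthogonal to no subsystem of type $A_2$ or $B_2$. For such $\mu$, theorem \ref{weights} applies to the whole weight space.

\section{The Lie algebra generated by the Casimir operators}

Now $\g$ is again arbitrary. In \S\ref{proj} and \S\ref{zero}, $M$ is an irreducible $\CC$-submodule of $V[\mu]$, and $L = L(M) + \C$. We use the notation of \S 3 for $L$.

\subsection{Spectral projections} \label{proj}

\begin{prop} \label{projections}
Let $\al$ be a root, and assume that $\al$ is long or that $\mu = 0$. Then $L$ contains the spectral projections $p_j$ of $\ka_\al$. Consequently $\ka_\al$ is scalar or belongs to a single factor $L_i$. If it has at least three eigenvalues on $M$, then $L_i = \sl(M_i)$.
\end{prop}

\begin{proof}
We show that, for each root $\beta$, $L$ contains every block $p_{j'}\ka_\beta p_j$ with $j \neq j'$, and hence also $\sum_j p_j\ka_\beta p_j$. These elements then generate $L$ together with $1$, and they are eigenvectors of each $\ad p_j$. So $p_j$ normalizes $L$, and proposition \ref{idem} gives all the assertions.

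The algebra $L$ contains $c = \sum_j j(j+1)p_j$, so it is the sum of its eigenspaces under $\ad c$. On the blocks going from $j$ to $j+1$, $j+2$, $j+3$, the operator $\ad c$ has the respective eigenvalues
$$
2j+2, \qquad 4j+6, \qquad 6j+12 .
$$
On the reverse blocks it has the opposite ones.

If $\al$ is long, only the first kind occurs, by (\ref{band}). The eigenvalues are then nonzero and pairwise distinct, so the blocks lie in $L$.

Let $\al$ be short and $\mu = 0$. Conjugation by $s_\al = \sum (-1)^jp_j$ permutes the $\ka_\beta$, so it preserves $L$. It separates the blocks with $j'-j$ even from those with $j'-j$ odd. By (\ref{band}), this is enough unless $\g$ has type $G_2$.

In type $G_2$, the block from $j$ to $j+1$ must still be separated from the block from $i$ to $i+3$ when $j = 3i+5$, and likewise for their reverses. Let $\al'$ be a long root orthogonal to $\al$. Then $s_\al s_{\al'} = -1$ in $W$. This element commutes with all the $\ka_\beta$, so it is scalar on $M$. By the case of long roots we have $s_{\al'} \in L$, hence $s_\al \in L$. Now $\ad s_\al$ acts on the two blocks by $-2(-1)^j$ and $-2(-1)^i$. These are distinct, because $j = 3i+5$ and $i$ have opposite parities.
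\end{proof}

\subsection{Zero weight spaces} \label{zero}

\begin{theo} \label{gl}
If $\mu = 0$ and $M$ is not quadratic, then $L(M) = \gl(M)$.
\end{theo}

\begin{proof}
On $V[0]$, the sum $\sum_{\al>0}\ka_\al$ is the Casimir operator of $\g$. It acts on $M$ by a positive scalar, so $L(M) = L$. By proposition \ref{projections}, it remains to show that $L$ has only one simple factor.

Each $s_\beta$ is a function of $\ka_\beta$, so it acts on at most one tensor factor of $M$. Conjugation by $s_\beta$ therefore preserves each $L_i$. Since $W$ is transitive on the roots of a given length, the $\ka_\al$ of a given length are all scalar or all belong to the same factor. So there is only one factor, unless $M = M_1 \otimes M_2$, with the long roots acting on $M_1$, the short roots acting on $M_2$, and both factors of dimension $>1$. Assume that we are in this case. Then
\begin{equation} \label{equal}
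\ka_{s_\al\beta} = \ka_\beta \ \text{ on } M \quad \text{whenever } \al \text{ and } \beta \text{ have different lengths.}
\end{equation}
In types $B_n$ and $G_2$, the long reflections permute the short roots transitively up to sign. So the short $\ka_\beta$ are all equal and cannot generate a simple Lie algebra. Type $C_n$ is excluded in the same way, with the lengths exchanged.

There remains type $F_4$. Consider a subalgebra $\so_5$ with roots $\pm\eps_1\pm\eps_2$, $\pm\eps_1$, $\pm\eps_2$. Let $j$ be a spin occurring in $M$ for the long roots, and $k$ one occurring for the short roots. By the tensor decomposition and (\ref{equal}), some nonzero $v \in M$ has spin $j$ for both $\eps_1\pm\eps_2$ and spin $k$ for both $\eps_1,\eps_2$. After projecting, we can take $v$ in a simple $\so_5$-module $E$, of highest weight $(a,b)$.

The restriction of $E$ to $\so_4$ is the multiplicity-free sum of the types $(m_1,m_2)$ with $a \geq m_1 \geq b \geq |m_2|$. The type $(m_1,m_2)$ has spins $(m_1\pm m_2)/2$, so $v$ has type $(2j,0)$. Write $\so_5 = \so_4 \oplus \mathfrak{p}$. By the Gelfand-Tsetlin formulas \cite{MOL}, $\mathfrak{p}$ has nonzero matrix elements between any two types of $E$ which differ by $\pm\eps_i$. A type $(2j\pm2,0)$ or $(2j,2)$ of $E$ is reached from $(2j,0)$ in two steps through a unique intermediate type. So $\mathfrak{p}\otimes\mathfrak{p}$ has a nonzero matrix element between the two. Since both spins change by $\pm1$, this matrix element comes from the component of spins $(1,1)$. The zero weight vector of that component is $T = \ka_{\eps_1}-\ka_{\eps_2}$, and $\langle j\,0;1\,0|j\pm1\,0\rangle \neq 0$. Hence $Tv$ has a nonzero component in each of these three types that occurs in $E$.

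But $Tv = 0$, so none of them occurs. If $j \geq 2$, the absence of $(2j-2,0)$ gives $b > 2j-2 \geq 2$, and then $(2j,2)$ occurs. Thus $j \leq 1$. If $j = 0$, then $b = 0$, and the absence of $(2,0)$ gives $a \leq 1$, hence $k \leq 1$. There are at least two long spins, so they are $0$ and $1$. Taking $j = 0$, we find that all short spins are at most $1$. So $M$ is quadratic, a contradiction.
\end{proof}

\subsection{Isomorphic representations} \label{iso}

Let $N = N_0 \oplus N_1 \oplus \dots \oplus N_t$ be a $\CC$-submodule of $V[0]$. We assume that $N_0$ is a sum of quadratic irreducible submodules, and that $N_1,\dots,N_t$ are irreducible and not quadratic.

\begin{prop} \label{product}
Assume that $R_{N_1},\dots,R_{N_t}$ satisfy the hypothesis of theorem \ref{main}. Then $L(N)$ contains $0 \times \sl(N_1)\times\dots\times\sl(N_t)$.
\end{prop}

\begin{proof}
The Lie algebra $L(N)$ has a faithful semisimple representation, so it is reductive. By theorem \ref{gl}, for $i \geq 1$ exactly one of its simple ideals, say $\mathfrak{a}_i$, acts nontrivially on $N_i$, and $\mathfrak{a}_i \simeq \sl(N_i)$. We have to show that $\mathfrak{a}_i$ kills the other summands.

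Choose $\al$ such that $\ka_\al$ has at least three eigenvalues on $N_i$. They are real, so $\ad\ka_\al$ has at least five eigenvalues on $\mathfrak{a}_i$. It has at most three on $\gl(M)$ if $M$ is quadratic. Hence $\mathfrak{a}_i$ kills $N_0$.

Suppose $\mathfrak{a}_i = \mathfrak{a}_j$ with $i \neq j$. Then $N_j$ is isomorphic to $N_i$ or to its dual as a module over this ideal, and the center of $L(N)$ acts by scalars on both. In suitable bases we thus have, for all $\al$,
$$
\ka_\al|_{N_j} = \ka_\al|_{N_i} + c_\al \qquad \text{or} \qquad \ka_\al|_{N_j} = -{}^t(\ka_\al|_{N_i}) + c_\al .
$$
Taking traces, we see that the scalar $c_\al$ only depends on the length of $\al$. The actions of $W$ on $N_j$ and on $N_i$ (respectively its dual) induce the same permutations of the $\ka_\al$. By Schur's lemma they differ by a character. So the two equivariant connections differ by one of rank one, and $R_{N_j}$ is a twist of $R_{N_i}$ or of its dual.

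If $\g$ is simply laced we can say more. By (\ref{band}) and irreducibility, the spins occurring in $N_i$ are consecutive, and there are at least three of them. The gaps between successive eigenvalues of $\ka_\al$ are therefore increasing, and they determine the spins. The same holds for $N_j$. This excludes the second case and gives $c_\al = 0$ in the first, so $R_{N_i} \simeq R_{N_j}$.
\end{proof}

The same remark on spins describes the quadratic irreducible $M$ of dimension $>1$, for $\g$ simply laced. Their spins are $j$ and $j+1$, so $\ka_\al = a + bs_\al$ on $M$, with $b \neq 0$. Up to scalars, $L(M)$ is then the image of the infinitesimal Hecke algebra of $W$, which is determined in \cite{TRANSP,IH2}.

\section{Proof of theorems \ref{main} and \ref{weights}}

The representations $V_q$ are defined over $\Q(q)$. Irreducible constituents, isomorphism up to twist, and Zariski closures are compatible with extensions of algebraically closed fields. The algebraic closure of $\Q(q)$ embeds in $\k$, and also in an algebraic closure of $K$ through $q \mapsto e^{2\pi\ii h}$. By \S\ref{cas}, it is therefore enough to treat the representations $R_M$.

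The first assertion of theorem \ref{main} follows from theorem \ref{gl} and proposition \ref{lie}. For the second one, we write $R = R_N$ as in \S\ref{iso}, replacing $V$ by a multiple of itself if needed. Let $G$ be the closure of $R(B)$. By propositions \ref{product} and \ref{lie}, $G$ contains the product of the $\SL(N_i \otimes K)$ for $i \geq 1$. So does its derived group, which is the closure of $R(B')$. This derived group projects onto $G_0$, and it is contained in the product of $G_0$ with these special linear groups. Hence it is equal to this product.

We now prove theorem \ref{weights}. Let $G$ be the connected semisimple subgroup of $\GL(M)$ with Lie algebra $[L(M),L(M)]$. The connection form takes its values in $\C + \mathrm{Lie}\,G$, so $R_M(P)$ lies in $K^\times G(K)$. By proposition \ref{lie}, the closure of $R_M(P')$ is $G$. Part (1) is then proposition \ref{projections}.

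Let $\g$ be simply laced. Each non-scalar $\ka_\al$ belongs to one factor, and those in different factors commute. Those in the $i$-th factor generate the simple Lie algebra $L_i$ modulo scalars. So they cannot be split into two nonempty families commuting with each other, and they form one connected component of the graph. Finally $\C + L_i$ contains a spectral projection different from $0$ and $1$, and Serre's theorem applies.

It remains to prove corollary \ref{unit}. For $|q| = 1$, the module $V_q$ carries a contravariant Hermitian form for which the generators satisfy $E_i^* = F_i$; see \cite{KIR,WEN}. It depends continuously on $q$ and is positive definite at $q = 1$, hence also for $q$ close to $1$. On $V_q[0]$, the operator $\sigma_i$ is a function of the self-adjoint operator $F_iE_i$, and its eigenvalues have modulus $1$. So it is unitary. The closure of the image of $B$ in a non-quadratic constituent is then a compact subgroup of the unitary group, and it is Zariski-dense in $\GL_N(\C)$ by theorem \ref{main}. It is therefore the whole unitary group.

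\end{document}
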